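\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\D{\mathrm{D}}
\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cN{{\mathcal N}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\sE{{\mathsf E}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\sExt{{\mathcal E}xt}
\def\RHom{\mathbf{R}\mathrm{Hom}}
\def\REnd{\mathbf{R}\mathrm{End}}
\def\MF{\mathrm{MF}}
\def\HH{\mathrm{HH}}
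\def\Lot{\otimes^{\mathbf L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\coker}{coker}

\title{Contraction algebra and classification of singular flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hua and Toda recovered invariants of a smooth 3-fold flop from its contraction algebra equipped with an $A_\infty$-structure. It is now known that the algebra alone classifies smooth flops, and that it does not classify singular ones. We prove that flopping contractions of Gorenstein terminal 3-folds are classified by the contraction algebra together with, at each singular point, one matrix factorization of the local equation with coefficients in that algebra. No $A_\infty$-structure is needed. An equivariant version recovers the base of a terminal flop of any index.
\end{abstract}

\section{Introduction}
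\subsection{Motivation}
Let $f:X\to Y=\Spec R$ be a three dimensional flopping contraction over $\CC$, with $R$ complete local. Donovan and Wemyss \cite{DW16,DW19} attached to $f$ a finite dimensional algebra $A_{con}$, the base of the universal noncommutative deformation of the exceptional curves. They conjectured that it determines $R$ when $X$ is smooth. For smooth $X$ with one exceptional curve, Hua and Toda \cite{HT} equipped $A_{con}$ with an $A_\infty$-structure. From the resulting object they recovered the singularity category $\D_{sg}(R)$, the category $\cC^b\subset \D^b(X)$ of complexes killed by $\mathbf Rf_*$, and the Gopakumar--Vafa invariants. They also recovered $R$ when it is weighted homogeneous.

This has since been improved in two ways. Hua--Keller \cite{HK} and Booth \cite{Booth} showed that the $\ZZ$-graded form of the $A_\infty$-structure always determines $R$, and Booth's theorem allows $X$ to be singular. Jasso--Keller--Muro \cite{JKM} and Karmazyn--Lepri--Wemyss \cite{KLW} showed that for \emph{smooth} $X$ this structure is determined by the underlying algebra. Together these results prove the conjecture, and they are the basis of the classification of smooth flops by Brown and Wemyss \cite{BW}.

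The flops met in the minimal model program are usually singular. For these, Booth \cite[Section~8]{Booth} observed that $A_{con}$ does not determine $R$, so that one is left with the whole $A_\infty$-structure. Wemyss \cite[Section~1.9]{Wem} expects that this is more than necessary. He asks how little information suffices when $X$ has Gorenstein terminal singularities, and notes that \cite{JKM,KLW} do not address this case. In this article we show that the missing information is underived and is located at the singular points of $X$.

\subsection{Results and the organization of the paper}
Let $X$ be Gorenstein terminal, with any number of exceptional curves. At a singular point $p$, the 3-fold $X$ is a hypersurface $W_p=0$. The universal deformation of the exceptional curves gives a matrix factorization of $W_p$ with coefficients in $A_{con}$. In Section~\ref{sec:pre} we call $A_{con}$, together with these finitely many factorizations, the \emph{marked contraction algebra}. Our main result (Theorem~\ref{main}) is the following.
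\begin{quote}
\emph{Two flopping contractions of Gorenstein terminal 3-folds, with complete local bases, are isomorphic if and only if their marked contraction algebras are isomorphic.}
\end{quote}
For smooth $X$ the marking is empty, and we get back the Donovan--Wemyss conjecture.

The central step is in Section~\ref{sec:struc}. The Ext algebra of the exceptional curves is computed by $A_{con}$ in degrees at most two, and by the singular points of $X$ in degrees at least four. We show that these two parts fit together in only one way. It follows that the marked algebra determines the $A_\infty$-structure, the categories $\cC^b$ and $\D_{sg}(R)$, and the ring $R$ (Theorem~\ref{recon}). In Section~\ref{sec:flop} we pass from $R$ to $X$.

In Section~\ref{sec:index} we drop the Gorenstein condition. The base of any terminal flop is determined by its weights and the equivariant marked algebra of its index one cover (Theorem~\ref{index}).

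Section~\ref{sec:exam} contains examples. For an irreducible curve, the marking at a node is just a pair of elements $a,b\in A_{con}$ with $ab=ba=0$ (Corollary~\ref{nodal}). We also show that the factorizations cannot be omitted: there are continuous families of flops with the same contraction algebra and the same singular points, even with $X$ factorial. We do not determine which marked algebras arise from flops.

\section{Preliminary}\label{sec:pre}
\subsection{Contraction algebra}
All algebras and morphisms are over $\CC$. Except in Section~\ref{sec:index}, a \emph{flopping contraction} is a projective birational morphism $f:X\to Y=\Spec R$ which contracts no divisor and is not an isomorphism, where $X$ is normal and
\[
R=\CC[[x]]/(W),\qquad x=(x_1,\dots,x_4),
\]
is an isolated compound Du Val singularity. Then $X$ is Gorenstein terminal. Its singular locus $\Sigma$ is a finite set of hypersurface singularities on the exceptional curve $C=C_1\cup\dots\cup C_n$, and each $C_i$ is isomorphic to $\PP^1$.

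We recall some facts from \cite[Section~3]{VdB} and \cite{DW16,DW19}. There are indecomposable bundles $\cN_1,\dots,\cN_n$, canonical up to isomorphism, with $\deg \cN_i|_{C_j}=-\delta_{ij}$. Put $\cN=\bigoplus\cN_i$ and $N=f_*\cN$. Then $\cU=\cO_X\oplus\cN$ is a tilting bundle, and
\[
\Lambda=\End_X(\cU)\cong\End_R(R\oplus N)
\]
is a maximal Cohen--Macaulay $R$-module. The equivalence $-\Lot_\Lambda\cU:\D^b(\text{mod-}\Lambda)\to\D^b(X)$ matches the perfect complexes on the two sides. Let $e\in\Lambda$ be the idempotent of the summand $R$. The contraction algebra is
\[
A=A_{con}=\Lambda/\Lambda e\Lambda=\End_{\D_{sg}(R)}(N).
\]
Its simple modules $S_1,\dots,S_n$ are one dimensional and correspond to the sheaves $\cO_{C_i}(-1)$. We write $S=\bigoplus S_i$ and $\cF=\bigoplus\cO_{C_i}(-1)$. The idempotents $e_i$ of the summands $N_i=f_*\cN_i$ span a subalgebra $\ell\cong\CC^n$ of $A$.

Since $\Lambda$ is Cohen--Macaulay and the singularity is isolated, $\Ext^1_R(N,N)=0$. The category $\D_{sg}(R)$ is 2-periodic and 2-Calabi--Yau. So $A$ is symmetric, and in particular self-injective.

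We identify $\D_{sg}(R)$ with the category $\MF(W)$ of matrix factorizations \cite{Eis,Dyc}. All dg-categories are $\ZZ$-graded, and brackets are supercommutators. A factorization over a local ring is \emph{minimal} if its differential vanishes at the closed point. Every factorization is the direct sum of a minimal one and a contractible one.

\begin{lemma}\label{atiyah}
If $A$ has a simple projective module, then $f$ is a small resolution of the ordinary double point and $A=\CC$.
\end{lemma}
\begin{proof}
In this case $\End_{\D_{sg}(R)}(N_i)=\CC$ for some $i$. Let $d$ be the differential of the minimal factorization of $N_i$. Then $x_j=[d,h_j]$ for some odd endomorphisms $h_j$. Differentiating in a direction $v\in\CC^4$ gives $v_j=[\partial_vd,h_j]$ at the origin.

Suppose that $v$ lies in the kernel of the Hessian of $W$, so that $\partial_vW=\sum a_jx_j$ with $a_j(0)=0$. As $[d,\partial_vd]=\partial_vW$, the odd endomorphism $\partial_vd-\sum a_jh_j$ is closed. It is exact because $\Ext^1_R(N_i,N_i)=0$, so it vanishes at the origin. Hence $\partial_vd$ vanishes there, and $v=0$. Thus $R$ is an ordinary double point, whose only flopping contractions are its two small resolutions.
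\end{proof}

\subsection{The derived contraction algebra}
Let $\Gamma=\Lambda/^{\mathbf L}\Lambda e\Lambda$ be the derived quotient. It is a dg-algebra in non-positive degrees with $H^0\Gamma=A$. We use the following results, none of which requires $X$ to be smooth.

\begin{theorem}\label{known}
\begin{enumerate}
\item \emph{(\cite{KY,Booth})} The restriction functor $\D(\Gamma)\to\D(\Lambda)$ is fully faithful.
\item \emph{(\cite[Sections~6.4, 7.2]{Booth})} $\Gamma$ is quasi-isomorphic to $\tau^{\le0}\REnd_{\D_{sg}(R)}(N)$. Hence $H^\bullet\Gamma=A[\eta]$ with $\deg\eta=-2$. The dg-algebra $\REnd_{\D_{sg}(R)}(N)$ is the derived localization of $\Gamma$ at $\eta$.
\item \emph{(\cite{Tak})} Every nonzero object generates $\D_{sg}(R)$ as a thick subcategory. Hence $\D_{sg}(R)$ is the dg-category of perfect modules over $\REnd_{\D_{sg}(R)}(N)$.
\item \emph{(\cite[Theorem~5.9]{HK})} The action of $R$ identifies $\HH^0(\D_{sg}(R))$ with the Tjurina algebra $R/(\partial_1W,\dots,\partial_4W)$.
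\end{enumerate}
\end{theorem}

The dg-algebra $\REnd_{\D_{sg}(R)}(N)$ is the $\ZZ$-graded form of the $\infty$-contraction algebra of \cite{HT}.

\subsection{The marking}
Put $\cE=A\Lot_\Lambda\cU$. Finite dimensional $A$-modules are iterated extensions of the $S_i$, so they correspond to sheaves. Therefore $\cE$ is a sheaf of left $A\otimes\cO_X$-modules, flat over $A$, and an $A$-module $L$ corresponds to $L\otimes_A\cE$. This is the universal noncommutative deformation of \cite{DW16,DW19}.

For $p\in\Sigma$, let $\cO_p=\CC[[x]]/(W_p)$ be the completed local ring of $X$, and let $\cE_p=\cE\otimes\cO_p$. Choose an exact sequence of finitely generated left $A\otimes\cO_p$-modules
\begin{equation}\label{syz}
0\to M_p\to F_1\to F_0\to\cE_p\to0
\end{equation}
with $F_0$ and $F_1$ projective. The module $M_p$ is flat over $A$. It is well defined up to \emph{stable isomorphism}, that is, isomorphism modulo the maps which factor through projective modules.

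Each $S_i\otimes_AM_p$ is a second syzygy of $\cO_{C_i}\otimes\cO_p$, so it is maximal Cohen--Macaulay or zero. Hence
\[
\mathrm{Tor}_j^{A[[x]]}(S_i,M_p)=\mathrm{Tor}_j^{\CC[[x]]}(\CC,S_i\otimes_AM_p)=0\qquad(j\ge2).
\]
So $M_p$ has projective dimension at most one over $A[[x]]$. In other words, it is the cokernel of a matrix factorization of $W_p$ by projective $A[[x]]$-modules.

\begin{definition}
The \emph{marked contraction algebra} of $f$ is $(A,(\cO_p,M_p)_{p\in\Sigma})$. An \emph{isomorphism} to the marked contraction algebra of $f':X'\to Y'$ consists of
\begin{enumerate}
\item an algebra isomorphism $\alpha:A\to A'$;
\item a bijection $p\mapsto p'$ from $\Sigma$ to $\Sigma'$, and isomorphisms $\theta_p:\cO_p\to\cO_{p'}$;
\item stable isomorphisms $M_p\to M'_{p'}$, linear over $\alpha\otimes\theta_p$.
\end{enumerate}
\end{definition}

An isomorphism of flopping contractions carries $\cN$ to a bundle isomorphic to $\cN'$. It therefore induces an isomorphism of marked algebras, in which $\alpha$ is well defined up to an inner automorphism.

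\section{Reconstruction of the $A_\infty$-structure}\label{sec:struc}
A \emph{dg $\ell$-algebra} is a dg-algebra with a unital homomorphism from $\ell$, whose image need not be central. These form a model category, in which the weak equivalences are the quasi-isomorphisms and the fibrations are the surjections. The dg-functors
\begin{equation}\label{functors}
\D^b(\text{mod-}A)\xrightarrow{-\otimes_A\cE}\D^b(X)\longrightarrow\prod_{p\in\Sigma}\D_{sg}(\cO_p)
\end{equation}
induce morphisms of dg $\ell$-algebras
\[
\sE_A=\REnd_A(S)\xrightarrow{\ u\ }\sE_X=\REnd_X(\cF)\xrightarrow{\ v\ }\sE_\Sigma=\prod_{p\in\Sigma}\REnd_{\D_{sg}(\cO_p)}(\cF_p).
\]
We will recover the middle term from the composite. The first lemma starts from the Tor computation in the proof of \cite[Theorem~3.7]{HT}.

\begin{lemma}\label{low}
The map $H^i(u)$ is bijective for $i\le2$ and injective for $i=3$. If $A$ has no simple projective module, then the image of $H^3(u)$ contains every morphism $\cF\to\cF[3]$ which factors through a perfect complex.
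\end{lemma}
\begin{proof}
The minimal factorization of $N$ gives an exact sequence $0\to N\to R^a\to R^a\to N\to0$. Apply $\Hom_R(-,R\oplus N)$. Since $\Ext^1_R(N,R\oplus N)=0$, we obtain a resolution of left modules
\[
0\to\Lambda(1-e)\to(\Lambda e)^a\to(\Lambda e)^a\to\Lambda(1-e)\to A\to0,
\]
as in \cite{DW16}. As $S_ie=0$, there is a triangle in $\D^b(\text{mod-}A)$
\[
T_i[3]\to S_i\Lot_\Lambda A\to S_i\to T_i[4]
\]
in which $T_i$ is a one dimensional module. Apply $\RHom_A(-,S_j)$ and use adjunction. We get $\Ext^q_A(S_i,S_j)=\Ext^q_\Lambda(S_i,S_j)$ for $q\le2$, and an exact sequence
\[
0\to\Ext^3_A(S_i,S_j)\to\Ext^3_\Lambda(S_i,S_j)\to\Hom_A(T_i,S_j).
\]

Suppose that $\xi:S_i\to S_j[3]$ factors through a perfect complex $V$ of $\Lambda$-modules. The corresponding map $T_i[3]\to S_j[3]$ then factors through the perfect complex $V\Lot_\Lambda A$. If this map is nonzero it is invertible, so $S_j$ is perfect over $A$. As $A$ is self-injective, $S_j$ would be projective. So the map is zero, and $\xi$ comes from $\Ext^3_A(S_i,S_j)$.
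\end{proof}

\begin{lemma}\label{high}
The map $H^i(v)$ is bijective for $i\ge4$ and surjective for $i=3$. Every element of $\ker H^3(v)$ factors through a perfect complex.
\end{lemma}
\begin{proof}
The sheaf $\cF$ has depth one at the closed points of $C$, so its second syzygy is locally maximal Cohen--Macaulay. Hence for $i\ge3$ the sheaf $\sExt^i(\cF,\cF)$ is supported on $\Sigma$, with stalk $\Hom_{\D_{sg}(\cO_p)}(\cF_p,\cF_p[i])$ at $p$. Coherent cohomology on $X$ vanishes above degree one. So for $i\ge3$ the local to global spectral sequence gives
\[
0\to H^1(X,\sExt^{i-1}(\cF,\cF))\to H^i\sE_X\to H^i\sE_\Sigma\to0.
\]
The left term vanishes for $i\ge4$.

Choose a surjection $\cV\to\cF$ from a vector bundle. Away from $\Sigma$ the sheaf $\cF$ has projective dimension at most two, so $\sExt^2(\cF,\cV)\to\sExt^2(\cF,\cF)$ is surjective there. Its cokernel has finite support, so it is surjective on $H^1$. Thus every element of $\ker H^3(v)$ factors through $\cV[3]$.
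\end{proof}

\begin{corollary}\label{middle}
If $A$ has no simple projective module, then $u$ and $v$ give an exact sequence
\[
0\to H^3\sE_A\to H^3\sE_X\to\coker H^3(vu)\to0.
\]
\end{corollary}
\begin{proof}
By the two lemmas, $H^3(u)$ is injective, $H^3(v)$ is surjective, and the kernel of $H^3(v)$ lies in the image of $H^3(u)$.
\end{proof}

The next lemma is an analogue of the lifting property of Moore--Postnikov factorizations. Its proof follows Sullivan's construction of relative models. Call a dg $\ell$-algebra $P$ \emph{coconnected} if $H^{<0}P=0$ and $H^0P=\ell$.

\begin{lemma}\label{lift}
Let $u:P\to Q$ be a morphism of coconnected dg $\ell$-algebras, and let $c\ge1$. Suppose that $H^i(u)$ is bijective for $i<c$ and injective for $i=c$.
\begin{enumerate}
\item $u$ factors through a quasi-isomorphism $\bigcup_jP_j\to Q$, where $P_0=P$ and $P_{j+1}$ is obtained from $P_j$ by freely adjoining an $\ell$-bimodule $V_j$ in degrees $\ge c$ with $dV_j\subset P_j$.
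\item Let $v':Q'\to T$ be a morphism with $H^i(v')$ bijective for $i>c$ and surjective for $i=c$. Let $u':P\to Q'$ and $v:Q\to T$ satisfy $vu=v'u'$ in the homotopy category. Then there is $\psi:Q\to Q'$ in the homotopy category with $\psi u=u'$ and $v'\psi=v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $P_j$ is coconnected and that the cone $Z_j$ of $P_j\to Q$ has no cohomology below degree $c$. This holds for $j=0$. Put $V_j=H^\bullet Z_j$. Since $\ell$-bimodules are semisimple, we can represent each $z\in V_j$ by a pair $(p_z,q_z)$, depending $\ell$-bilinearly on $z$, where $p_z\in P_j$ is a cocycle mapping to $dq_z\in Q$. Define $P_{j+1}\to Q$ by $dz=p_z$ and $z\mapsto q_z$.

The complex $P_{j+1}/P_j$ is filtered by word length, with quotients $P_j\otimes_\ell(V_j\otimes_\ell P_j)^{\otimes m}$ for $m\ge1$. The $m$-th quotient has cohomology in degrees $\ge mc$. Hence $P_{j+1}/P_j$ has no cohomology below degree $c$, and its $H^c$ is the degree $c$ part of $V_j$. In particular $P_{j+1}$ is coconnected. In the triangle
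\[
P_{j+1}/P_j\to Z_j\to Z_{j+1},
\]
the first map is surjective on cohomology and bijective in degrees $\le c$. So $H^{<c}Z_{j+1}=0$, and $Z_j\to Z_{j+1}$ is zero on cohomology. The colimit of the $Z_j$ is therefore acyclic.

(2) We may assume that $P$ is cofibrant, that $Q=\bigcup P_j$, that $v'$ is surjective, and that all the maps are strict. As $u$ is a cofibration, we may change $v$ by a homotopy so that $vu=v'u'$ holds strictly. The kernel $J$ of $v'$ has $H^iJ=0$ for $i>c$.

Set $\psi=u'$ on $P_0$, and suppose that $\psi$ is defined on $P_j$. For $z\in V_j$ choose $y\in Q'$ with $v'(y)=v(z)$. Then $\psi(dz)-dy$ is a cocycle of $J$ of degree greater than $c$, so it equals $dy'$ with $y'\in J$. Make these choices $\ell$-bilinearly and put $\psi(z)=y+y'$.
\end{proof}

\begin{theorem}\label{recon}
Let $f$ and $f'$ be flopping contractions, and let $\alpha:A\to A'$ underlie an isomorphism of their marked contraction algebras. Then:
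\begin{enumerate}
\item $\sE_X\simeq\sE_{X'}$, and the categories $\cC^b$ of $f$ and $f'$ are quasi-equivalent.
\item There is a quasi-isomorphism $\Gamma\simeq\Gamma'$, and a quasi-equivalence $\D_{sg}(R)\simeq\D_{sg}(R')$ taking $N$ to $N'$. Both induce $\alpha$ up to an inner automorphism.
\item $R\cong R'$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{atiyah}, we may assume that $A$ has no simple projective module. Number the curves so that $\alpha(e_i)\equiv e_i'$ modulo the radical. After conjugating by the unit $\sum e_i'\alpha(e_i)$, we have $\alpha(e_i)=e_i'$. We identify $A$ with $A'$ and $\cO_p$ with $\cO_{p'}$.

(1) The sequence \eqref{syz} gives maps of complexes of $A$-flat modules
\[
\cE_p\longleftarrow[M_p\to F_1\to F_0]\longrightarrow M_p[2].
\]
After applying $L\otimes_A-$ for any $L\in\D^b(\text{mod-}A)$, both become invertible in $\D_{sg}(\cO_p)$. So the composite \eqref{functors} is isomorphic to the dg-functor $(-\otimes_AM_p[2])_p$. The stable isomorphisms $M_p\to M'_{p'}$ identify this dg-functor with the one for $f'$. Thus we may identify $\sE_\Sigma$ with $\sE_{\Sigma'}$, in such a way that $vu=v'u'$ in the homotopy category of dg $\ell$-algebras.

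By Lemmas~\ref{low} and \ref{high}, Lemma~\ref{lift} applies with $c=3$. We obtain
\[
\psi:\sE_X\to\sE_{X'},\qquad \psi u=u',\qquad v'\psi=v.
\]
The first equation shows that $H^i(\psi)$ is bijective for $i\le2$, and the second shows this for $i\ge4$. In degree three, $\psi$ maps the sequence of Corollary~\ref{middle} for $f$ to the one for $f'$, and it is the identity on the outer terms. So $\psi$ is a quasi-isomorphism. The category $\cC^b$ corresponds to the complexes of $\Lambda$-modules with cohomology killed by $e$. It is therefore the thick subcategory generated by $\cF$, and (1) follows.

(2) We use Koszul duality, as in \cite{KY,KLW}. By Theorem~\ref{known}(1), $\sE_X=\REnd_\Gamma(S)$, and $u$ is restriction along $\Gamma\to A$. The biduality map
\[
L\to\RHom_{\sE_X}(\RHom_\Gamma(L,S),S)
\]
is invertible for $L=S$. Hence it is invertible for the truncations $L=\tau^{\ge-m}\Gamma$, which have finite dimensional cohomology. Now $\Gamma$ is the homotopy limit of these truncations. Also $\RHom_\Gamma(\Gamma,S)$ is the homotopy colimit of their duals, since $\RHom_\Gamma(\tau^{<-m}\Gamma,S)$ lies in degrees greater than $m$. So biduality holds for $L=\Gamma$, that is,
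\[
\Gamma\simeq\REnd_{\sE_X}(S)^{op}.
\]
Likewise $A\simeq\REnd_{\sE_A}(S)^{op}$, and restriction along $u$ gives the projection $\Gamma\to A$.

By Lemma~\ref{lift}(1) applied to $\ell\to\sE_X$ with $c=1$, the algebra $\sE_X$ has a model of the form $\ell\oplus Q^{>0}$. Over such a model, a dg-module $L$ with cohomology only in degree zero is quasi-isomorphic to the $\ell$-module $H^0L$. Indeed, if $L'\subset L^0$ is an $\ell$-complement to the coboundaries, then the submodule $L'\oplus L^{>0}$ maps quasi-isomorphically to both. So there is an isomorphism of $\sE_X$-modules $\psi^*S'\cong S$, and it gives $\Gamma\simeq\Gamma'$. Its restriction along $u$ is an automorphism of the $\sE_A$-module $S$, that is, a unit of $A$. The induced map on $H^0$ is conjugation by this unit.

The quasi-isomorphism takes $\eta$ to a generator of the free rank one $A$-module $H^{-2}\Gamma'$, hence to a unit multiple of $\eta'$. The rest of (2) follows from Theorem~\ref{known}(2) and (3).

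(3) This follows from (2), Theorem~\ref{known}(4) and the Mather--Yau theorem \cite{MY}.
\end{proof}

\begin{remark}
If $X$ is smooth then $\sE_\Sigma=0$, and Theorem~\ref{recon} reduces to the reconstruction results of \cite[Theorem~3.7]{HT} and \cite{JKM,KLW}. If $X$ is singular, Lemma~\ref{high} shows that $\sE_X$ has cohomology in infinitely many degrees. It is this part which the marking supplies.
\end{remark}

\section{Reconstruction of the flopping contraction}\label{sec:flop}

\begin{theorem}\label{main}
Two flopping contractions $f:X\to Y$ and $f':X'\to Y'$ are isomorphic if and only if their marked contraction algebras are isomorphic. Moreover, if $\alpha:A\to A'$ underlies an isomorphism of marked algebras, then up to an inner automorphism $\alpha$ is induced by an isomorphism of $f$ with $f'$.
\end{theorem}

The isomorphism $R\cong R'$ given by the Mather--Yau theorem need not carry $N$ to $N'$. To keep track of $N$ we use the following auxiliary statement.

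\begin{prop}\label{kernel}
Let $R=\CC[[x]]/(W)$ and $R'=\CC[[y]]/(W')$ be isolated compound Du Val singularities, and let $\Phi:\D_{sg}(R')\to\D_{sg}(R)$ be a quasi-equivalence. Then there is an isomorphism $\phi:R\to R'$ such that $H^0\Phi$ is isomorphic to the restriction of scalars $\phi_*$.
\end{prop}

The proof rests on a lemma which combines two familiar devices. One is the Clifford action of null-homotopies, as in \cite{Mur}. The other is a deformation whose obstructions are scalars, as for the weak bounding cochains of \cite{FOOO}.

\begin{lemma}\label{spinor}
Let $(O,\n)$ be a complete local noetherian algebra with residue field $\CC$, and let $(K,d)$ be a minimal matrix factorization over $O$. Suppose that every closed even endomorphism of $K$ is homotopic to an element of $O$. Suppose that $\gamma_1,\dots,\gamma_r$ are odd endomorphisms with $[d,\gamma_a]\in O$, whose ordered products form an $O$-basis of $\End(K)$. Then there are a nondegenerate quadratic form $q$ on $U=\CC^r$ and an isomorphism of superalgebras $\mathrm{Cl}(U,q)\otimes O\cong\End(K)$ under which $d$ lies in $U\otimes\n$.
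\end{lemma}
\begin{proof}
The elements $[\gamma_a,\gamma_b]$ are closed, hence scalar modulo $\n$. So $q(\tau)=(\sum\tau_a\gamma_a)^2 \bmod\n$ is a quadratic form. An odd endomorphism which supercommutes with everything is zero, since it commutes with the projection onto the even part. As the $\gamma_a$ generate $\End(K)$, the form $q$ is nondegenerate.

We construct an odd element $D=d+\sum\tau_a\gamma_a+\cdots$ of $\End(K)[[\tau]]$ with $D^2\in O[[\tau]]$. Suppose that $D^2$ is scalar in $\tau$-degrees below $j$, where $j\ge2$. The identity $[D,D^2]=0$ shows that its degree $j$ part is closed, hence scalar up to a coboundary. Adding a term of degree $j$ to $D$ removes the coboundary.

We have $D^2\equiv q(\tau)$ modulo $\n+(\tau)^3$. By the Morse lemma with parameters, there are coordinates $\sigma_a\equiv\tau_a$ modulo $\n+(\tau)^2$ such that $D^2-q(\sigma)\in O$. Expand $D=D_0+D_1+\cdots$ by degree in $\sigma$, and write $D_1=\sum\sigma_ag_a$. Then $g_a\equiv\gamma_a$ modulo $\n$, so the ordered products of the $g_a$ form a basis. The linear part of $D^2$ gives $[D_0,g_a]=0$, so $D_0=0$. The quadratic part then gives $D_1^2=q(\sigma)$.

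In this basis, $(\End(K)[\sigma],[D_1,-])$ is the Koszul complex of the regular sequence $\partial q/\partial\sigma_a$. So it has no odd cohomology. Let $D_j$ be the first nonzero term with $j\ge2$. Then $[D_1,D_j]=0$, so $D_j=[D_1,\xi]$ with $\xi$ even of degree $j-1$. Conjugation by $1+\xi$ removes $D_j$. In the limit, $D$ is conjugate to $D_1$. Setting $\tau=0$, we see that $d$ is conjugate to $\sum\sigma_a(0)g_a$, where $\sigma_a(0)\in\n$.
\end{proof}

For sequences $z,\zeta$ of four elements of a ring, let $\{z;\zeta\}$ be the Koszul factorization of $\sum z_i\zeta_i$. It is the exterior algebra on four generators with $d=\sum(z_i\iota_i+\zeta_i\epsilon_i)$, where $\iota_i$ and $\epsilon_i$ are contraction and multiplication.

Let $\phi:R\to B$ be a local homomorphism to a complete local algebra. Suppose that $z$ generates the ideal $(x_i-\phi(x_i))$ of $B[[x]]$, and that $W(x)=\sum z_i\zeta_i$. For bounded complexes $L$ of finite length $B$-modules, there is a natural isomorphism
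\begin{equation}\label{graph}
\{z;\zeta\}\otimes_BL\cong\phi_*L\quad\text{in }\D_{sg}(R).
\end{equation}
Indeed, $\sum z_i\iota_i$ gives a functorial $\CC[[x]]$-free resolution of $\phi_*L$, and $\sum\zeta_i\epsilon_i$ is a square zero null-homotopy of $W$ on it. This is the usual construction of the stabilization (\cite[Section~7]{Eis}, \cite[Section~2]{Dyc}).

\begin{proof}[Proof of Proposition~\ref{kernel}]
\emph{Step 1: a kernel for $\Phi$.} Put $B=R'$, and let $b_j\in B$ be the image of $y_j$. Let $\Delta=\{y-b;\zeta\}$ be a Koszul factorization of $W'(y)$ over $B[[y]]$. It is the twist of $\Delta_0=\Delta\otimes_B\CC$ by a Maurer--Cartan element $\mu\in\End^1(\Delta_0)\hat\otimes\m_B$.

Represent $\Phi$ by dg-functors $\MF(W')\xleftarrow{\pi}\cT\xrightarrow{\rho}\MF(W)$ which are quasi-equivalences, with $\pi$ surjective on objects and morphisms. Lift $\Delta_0$ to an object $T$. As $\ker\pi$ is acyclic, $\mu$ lifts order by order to a Maurer--Cartan element $\tilde\mu$. Twisting $\rho(T)\hat\otimes B$ by $\rho(\tilde\mu)$ gives a factorization $K$ of $W(x)$ over $O=B[[x]]$. The maps of dg $B$-algebras
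\begin{equation}\label{zigzag}
\End(\Delta)\xleftarrow{\ \pi\ }(\End(T)\hat\otimes B)_{\tilde\mu}\xrightarrow{\ \rho\ }\End(K)
\end{equation}
are quasi-isomorphisms, since they are so on the graded pieces of the complete $\m_B$-adic filtration. For $L$ as in \eqref{graph}, the twisted complex $(T\otimes L,\tilde\mu+d_L)$ maps to $\Delta\otimes_BL$ under $\pi$, and to $K\otimes_BL$ under $\rho$. Hence, naturally in $L$,
\begin{equation}\label{FM}
\Phi(L)\cong K\otimes_BL.
\end{equation}

\emph{Step 2: the hypotheses of Lemma~\ref{spinor}.} We have $[d,\epsilon_j]=y_j-b_j$ and $[d,\iota_j]=\zeta_j$. In the basis $\epsilon_I\iota_J$, the complex $\End(\Delta)$ is thus the 2-periodic Koszul complex of the sequence $(y-b,\zeta)$. Write
\[
\zeta_j=\partial_jW'(b)+\sum_kc_{jk}(y_k-b_k).
\]
Then $\End(\Delta)$ is quasi-isomorphic to the 2-periodic Koszul complex of the four elements $\partial_jW'(b)$ on $B$. They generate an ideal of depth three, so their Koszul homology vanishes above degree one. Therefore $B\to H^0\End(\Delta)\cong H^0\End(K)$ is surjective. In particular, the periodicity classes of $\Delta$ and $K$ correspond up to a unit of $B$.

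Put $\beta_j=\iota_j-\sum_kc_{jk}\epsilon_k$, regarded as an element of degree $-1$. Then $[d,\beta_j]=\partial_jW'(b)$. The products $\epsilon_I\beta_J$ again form a basis, so the ordered products $\beta_J$ give a basis of the $\ZZ/2$-graded cohomology of $\End(\Delta_0)$. The map $\pi$ in \eqref{zigzag} is a surjective quasi-isomorphism, so $\beta_j$ has a lift with the same coboundary. Apply $\rho$ to this lift. Replace $K$ by its minimal summand, and take the component on that summand. We obtain odd endomorphisms $\beta_j$ of $K$ with $[d,\beta_j]\in\m_B$. Their ordered products give a basis of the $\ZZ/2$-graded cohomology of $E_0=\End(K\otimes_B\CC)$.

Multiplication by $x_i$ on $K$ is homotopic to some $a_i\in B$, say $[d,h_i]=x_i-a_i$. Minimality gives $a_i\in\m_B$. Let $E_i=E_0/(x_1,\dots,x_i)$. As $x_i$ acts by zero on $H^\bullet E_{i-1}$, there is an exact sequence
\[
0\to H^\bullet E_{i-1}\to H^\bullet E_i\to H^{\bullet+1}E_{i-1}\to0,
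\]
whose last map sends $h_i\xi$ to $\xi$ for each cocycle $\xi$ of $E_{i-1}$. By induction, the ordered products of $h_4,\dots,h_1,\beta_1,\dots,\beta_4$ form a basis of $H^\bullet E_4=E_4$. By Nakayama's lemma they form a basis of $\End(K)$. So Lemma~\ref{spinor} applies with $r=8$.

\emph{Step 3: the kernel is a graph.} Let $s\in U\otimes\n$ correspond to $d$. The ideal generated by the components of $s$ contains $x_i-a_i=[d,h_i]$. So the derivative of $s$ in the $x$-directions at the closed point embeds $\CC^4$ as a subspace $V\subset U$.

This subspace has an isotropic complement. Indeed, $(V,q|_V)$ embeds as a graph in the hyperbolic space $V\oplus V^*\cong U$, and Witt's extension theorem applies. Choose linear coordinates with $q=\sum\xi_i\xi_i'$ in which the complement is $\{\xi=0\}$. Up to shift, $\mathrm{Cl}(U,q)\otimes O$ has only one graded module which is free of rank $16$ over $O$. So $K$ is $\{\xi(s);\xi'(s)\}$ or its shift.

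By the implicit function theorem, $(\xi_i(s))=(x_i-\phi_i)$ as ideals, for some $\phi_i\in\m_B$. This ideal contains $W$, so $x_i\mapsto\phi_i$ defines a homomorphism $\phi:R\to R'$. By \eqref{graph} and \eqref{FM}, $\Phi$ agrees with $\phi_*$ or $\phi_*[1]$ on complexes of finite length modules.

\emph{Step 4: conclusion.} Suppose that $\phi$ is not surjective. Then some nonzero tangent vector $v:R'\to\CC[t]/t^2$ is trivial on $R$. The map $\CC[t]/t^2\to\CC$ splits over $R$, hence also in $\D_{sg}(R')$. So the derivative of $\mu$ along $v$ is exact in $\End(\Delta_0)$, and therefore vanishes at $y=0$. But it equals $-\sum v_j\iota_j$ plus a combination of the $\epsilon_j$, a contradiction. Thus $\phi$ is a surjection between three dimensional domains, hence an isomorphism.

The category $\D_{sg}(R')$ is the idempotent completion of a Verdier quotient of the homotopy category of bounded complexes of finite length modules \cite[Section~2]{Orl}. So the natural isomorphism of Step~3 extends to all of $\D_{sg}(R')$.

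It remains to remove the shift. Choose coordinates with $W=x_1^2+w(x_2,x_3,x_4)$, and let $\kappa$ be the involution $x_1\mapsto-x_1$ of $R$. For finitely generated $R$-modules $L$ there is a natural exact sequence
\[
0\to\kappa_*L\to R\otimes_{\CC[[x_2,x_3,x_4]]}L\to L\to0,
\]
whose middle term is perfect. Hence $\kappa_*\cong[1]$, and we replace $\phi$ by $\phi\kappa$ if necessary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
One direction was noted in Section~\ref{sec:pre}. Conversely, Theorem~\ref{recon} and Proposition~\ref{kernel} give an isomorphism $\phi:R\to R'$ and a stable isomorphism $N\cong\phi_*N'$, which induce $\alpha$ up to an inner automorphism. Neither module has a free summand, so the stable isomorphism is represented by an isomorphism of modules.

Let $Y^\circ$ be the punctured spectrum of $R$. The line bundle $\det\cN^{-1}$ is ample, and the complement of $Y^\circ$ in the normal scheme $X$ has codimension two. Hence
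\[
X=\mathrm{Proj}\bigoplus_{j\ge0}H^0\big(Y^\circ,(\det N|_{Y^\circ})^{-j}\big),
\]
and $\cN$ is the reflexive extension of $N|_{Y^\circ}$. The same holds for $X'$. So the isomorphism $(R,N)\cong(R',N')$ extends to $(X,\cN)\cong(X',\cN')$.
\end{proof}

\section{Flops of higher index}\label{sec:index}
Let $X_0\to Y_0$ be a flopping contraction of terminal 3-folds, where $Y_0$ is complete local of index $r$. Let $Y=\Spec R$ be the index one cover, with its action of $G=\mu_r$ \cite{Reid}. Let $X$ be the normalization of $X_0$ in the function field of $Y$. Then $X\to Y$ is a $G$-equivariant flopping contraction in the sense of Section~\ref{sec:pre}.

We can write $R=\CC[[V]]/(W)$, where $V$ is a four dimensional representation and $W$ is semi-invariant with character $\chi$. We call $(V,\chi)$ the \emph{weights} of $Y_0$. They are usually written $\frac1r(a_1,a_2,a_3,a_4;e)$.

The bundle $\cN$ has a $G$-linearization which permutes the summands $\cN_i$. To see this, let $g$, of order $m$, generate the stabilizer of $C_i$, and let $\tilde g$ be any lift of $g$ to $\cN_i$. Then $a=\tilde g^m$ is a unit of the complete local algebra $\End(\cN_i)$. Taking for $a^{-1/m}$ a binomial series in $a$, we get a lift $\tilde ga^{-1/m}$ of order dividing $m$. Fix a linearization, and choose the sequences \eqref{syz} equivariantly. Then $G$ acts on $A$, on $\prod\cO_p$ and on $\bigoplus M_p$.

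\begin{theorem}\label{index}
Let $X_0\to Y_0$ and $X_0'\to Y_0'$ be terminal flopping contractions with the same index and weights. If the marked contraction algebras of their index one covers are $G$-equivariantly isomorphic, then $Y_0\cong Y_0'$.
\end{theorem}
\begin{proof}
We first show that the Tjurina algebras of $R$ and $R'$ are equivariantly isomorphic. In the case of Lemma~\ref{atiyah} both are $\CC$. Otherwise we run the proof of Theorem~\ref{recon} in the category of dg $\ell$-algebras with $G$-action. The unit $\sum e_i'\alpha(e_i)$ is invariant, and the functors and natural transformations used are equivariant. All the other choices, including those in Lemma~\ref{lift}, are splittings of maps of $\ell$-modules or $\ell$-bimodules, and can be averaged over $G$. We obtain an equivariant quasi-isomorphism $\Gamma\simeq\Gamma'$. By Theorem~\ref{known}, the Tjurina algebra is $\HH^0$ of the localization of $\Gamma$ at the generators of $H^{-2}\Gamma$. This is functorial for quasi-isomorphisms, and the claim follows.

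Now we repeat the argument of Mather and Yau \cite{MY} equivariantly. Choose coordinates $V=V_0\oplus V_1$, where $V_1$ lies in the Tjurina ideal of $W$ and $V_0$ maps isomorphically to the cotangent space of the Tjurina algebra. Do the same for $W'$. Then $V_0\cong V_0'$, and so $V_1\cong V_1'$. Hence the isomorphism of Tjurina algebras lifts to an equivariant automorphism of $\CC[[V]]$. We may therefore assume that $W$ and $W'$ have the same Tjurina ideal $I$.

The series $W_t=(1-t)W+tW'$ has character $\chi$. By Nakayama's lemma, there is a Zariski open set $O\subset\mathbb A^1$ containing $0$ and $1$ such that $W_t$ and its derivatives along $V$ generate $I\cdot\CC[O][[V]]$. So
\[
\partial_tW_t=aW_t+\xi(W_t)
\]
for a function $a$ and a vector field $\xi$ along $V$. By averaging, we take both to be invariant. The derivation $\partial_t-\xi$ preserves $(W_t)$. It therefore preserves the Tjurina ideal and its radical $(V)$, so $\xi$ vanishes at the origin. We integrate it on each jet space along a path from $0$ to $1$ in $O$. This gives an equivariant isomorphism $R\cong R'$, and we take invariants.
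\end{proof}

\section{Examples}\label{sec:exam}
\subsection{Nodal flops}
When the singular points of $X$ are ordinary double points, the marking can be written down inside the contraction algebra.

\begin{corollary}\label{nodal}
Suppose that $C$ is irreducible and that the singular points $p_1,\dots,p_m$ of $X$ are ordinary double points. Then the marking at $p_i$ is given by a pair $a_i,b_i\in\rad A$ with $a_ib_i=b_ia_i=0$. The flopping contraction is determined up to isomorphism by $(A;a_1,b_1,\dots,a_m,b_m)$.
\end{corollary}
\begin{proof}
Write $W_p=x_1x_2+x_3x_4$, and let $K$ be the Koszul factorization of rank four attached to $(x_1,x_3)$. By Kn\"orrer periodicity \cite{Kno}, the $\ZZ/2$-graded cohomology of $\End(K)$ is $\CC$, and every minimal factorization is a sum of copies of $K$ and $K[1]$.

The minimal factorization of $\cO_C\otimes\cO_p$ is the Koszul factorization on the three equations of $C$, so it has rank eight. Its class in the divisor class group of $\cO_p$ is zero. Hence it is $Z\otimes K$, where $Z=\CC\oplus\CC[1]$.

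Up to contractible summands, the factorization of $M_p$ is a deformation of $Z\otimes K$ over the local algebra $A$. The map $\End(Z)\to\End(Z\otimes K)$ is a quasi-isomorphism of dg-algebras. It therefore induces a bijection on gauge classes of Maurer--Cartan elements with coefficients in $\rad A$. Such an element for $\End(Z)$ is a matrix $\left(\begin{smallmatrix}0&a\\b&0\end{smallmatrix}\right)$ of square zero. Now apply Theorem~\ref{main}.
\end{proof}

\subsection{Type $cA$}
Let $g,h\in\CC[[x,y]]$ vanish at the origin, with $gh$ reduced. Let $Y$ be the hypersurface $uv=gh$, and put
\[
X=\{su=tg,\ sh=tv\}\subset\PP^1_{s:t}\times Y.
\]
The two charts of $X$ are the hypersurfaces $su=g$ and $tv=h$. The contraction algebra is $A=\CC[[x,y]]/(g,h)$, and $\cE=\cO_{\PP^1\times\Spec A}(-1)$. Write $\bar x,\bar y$ for the images of $x,y$ in $A$. If the first chart is singular, its marking is the Koszul factorization of $su-g(x,y)$ attached to the sequence $(u,x-\bar x,y-\bar y)$. The second chart is similar. The following examples show what is lost when part of the data is forgotten.

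\begin{enumerate}
\item Take $g=x$ and $h=y^2+x^m$ with $m\ge2$. Then $A=\CC[y]/y^2$ for every $m$, while $Y$ is a simple singularity of type $D_{m+2}$. As in Booth's example \cite{Booth}, the algebra alone is not enough. Here the singular point of $X$, of type $A_{m-1}$, separates the flops.

\item Take $g=xy$ and $h=(x-y)(x-\lambda y)$ with $\lambda\ne0,1$. For every $\lambda$ the 3-fold $X$ has exactly two nodes, and
\[
A=\CC[x,y]/(xy,\,x^2+\lambda y^2)\cong\CC[x,y]/(xy,\,x^2+y^2).
\]
But $Y$ depends on the cross ratio of the four lines $gh=0$. So the algebra and the singularities of $X$ together are not enough. Up to order and nonzero constants, the pairs of Corollary~\ref{nodal} are $(\bar x,\bar y)$ and $(\bar x-\bar y,\bar x-\lambda\bar y)$. They give four lines in $\rad A/\rad^2A$, which recover the cross ratio.

\item Take $g=x^2+y^3$ and $h=x^2+\lambda y^3$ with $\lambda\ne0,1$. Then $A=\CC[x,y]/(x^2,y^3)$, and $X$ is factorial, with two singular points of type $A_2$. Rescaling $y$ shows that each triple $(A,\cO_p,M_p)$, taken by itself, is independent of $\lambda$. However, $gh$ runs through Arnold's family $W_{1,0}$, in which $\lambda$ is a modulus \cite{AGV}. So even for minimal models, one isomorphism $\alpha$ has to match the factorizations at all the singular points at once.

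\item Take $g=x$ and $h=x-y^r$. Let $\mu_r$ act on $(u,v,y,x)$ with weights $(a,-a,1,0)$, where $a$ is prime to $r$. The quotient is a terminal flop of index $r$. Here $X$ is smooth, and the equivariant algebra $A=\CC[y]/y^r$ does not depend on $a$. So the hypothesis on the weights in Theorem~\ref{index} is needed.
\end{enumerate}

\end{document}
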